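\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\signs}{\{\pm 1\}}
\newcommand{\res}{\upharpoonright}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\dom}{dom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
  We construct a Borel graph of bounded degree with no Borel unfriendly coloring,
  answering a question of Conley--Tamuz. In fact, for every $\alpha > 1/3$, there is a
  hyperfinite Borel graph of bounded degree for which no Baire measurable two-coloring
  gives comeagerly many vertices a proportion $\alpha$ of oppositely colored neighbors,
  and likewise for a quasi-invariant measure. Finite pieces of the graph show that
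  randomized and quantum distributed algorithms need $\Omega(\log N)$ rounds to find
  locally optimal cuts in $N$-vertex graphs of bounded degree. We also show that Baire
  measurable unfriendly colorings do exist for Borel subgraphs of powers of acyclic
  Borel graphs of bounded degree.
\end{abstract}

\title[Unfriendly colorings]{Unfriendly colorings of Borel graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

All graphs in this paper are simple, undirected, and locally finite. A \emph{coloring} of
a graph $G$ on $X$ is any function $c \colon X \to \signs$. It is
\emph{$\alpha$-unfriendly} at $x$ if at least $\alpha \deg_G(x)$ neighbors of $x$ have
color $-c(x)$, and \emph{unfriendly} at $x$ if this holds for $\alpha = 1/2$. When no
vertex is mentioned, the condition is imposed at all of them. Maximum cuts of finite
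graphs are unfriendly, so by compactness every locally finite graph has an unfriendly
coloring.

A graph on a Polish space $X$ is \emph{Borel} if its adjacency relation is a Borel subset
of $X \times X$. We call it \emph{hyperfinite} if its connectedness relation is an
increasing union of Borel equivalence relations with finite classes. A set is
\emph{$G$-invariant} if it is a union of connected components. A Borel probability measure
is \emph{$G$-quasi-invariant} if every null set lies in a $G$-invariant null set. A
coloring is \emph{Baire measurable} if its color classes have the Baire property.

Thomas asked whether every locally finite Borel graph has a Borel unfriendly coloring.
Pelayo-G\'omez \cite{Pelayo} recently found a counterexample, whose degrees are unbounded
on every component. The question for graphs of bounded degree, raised by Conley--Tamuz
\cite{ConleyTamuz} (see also \cite[p.~90]{KechrisMarks} and
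\cite[Problem 9.7]{GrebikVidnyanszky}), was left open. We answer it, in a form that allows
both a negligible set of exceptions and a much weaker demand at each vertex.

\begin{introtheorem} \label{intro:main}
  Suppose that $\alpha > 1/3$. Then there are a Polish space $X$, a hyperfinite Borel
  graph $G$ on $X$ of bounded degree, and a $G$-quasi-invariant Borel probability measure
  $\mu$ on $X$ such that:
  \begin{enumerate}
    \item No Baire measurable coloring of $G$ is $\alpha$-unfriendly at comeagerly many
      points.
    \item No $\mu$-measurable coloring of $G$ is $\alpha$-unfriendly at $\mu$-almost
      every point.
  \end{enumerate}
  In particular, there is a Borel graph of bounded degree with no Borel unfriendly
  coloring.
\end{introtheorem}

Conley--Tamuz showed that a Borel graph of maximum degree $d$ has a Borel unfriendly
coloring if it has subexponential growth, and has one almost everywhere if the
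Radon--Nikodym cocycle of the measure is within $1/d$ of one along edges (see
\cite[Theorems 2 and 3]{ConleyTamuz}). The second part of the next result shows that
neither hypothesis can be relaxed to a bound $1 + \epsilon$ independent of the degree.

\begin{introtheorem} \label{intro:variants}
  Suppose that $\alpha = 1/2$, $d$ is a sufficiently large odd number, and
  $\epsilon > 0$. Then either one of the following can be added to the conclusion of
  Theorem \ref{intro:main}:
  \begin{enumerate}
    \item The graph $G$ is $d$-regular.
    \item Balls of radius $r$ have $O((1 + \epsilon)^r)$ points, and
      $\mu(\phi(A)) \le (1 + \epsilon) \mu(A)$ whenever $A$ is Borel and
      $\phi \colon A \to X$ is a Borel injection sending each point to a neighbor.
  \end{enumerate}
\end{introtheorem}

Our results parallel the analysis of matchings by Conley--Miller \cite{ConleyMiller}.
For acyclic locally finite Borel graphs of degree at least two, they traced the failure of
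Baire measurable perfect matchings to rays along which each choice forces the next. The
parity along such rays need not admit a definable choice. When there are no such rays, the
consequences of each choice are finite, and a category argument produces a matching. We
use such an argument for Theorem \ref{intro:trees}.

For Theorem \ref{intro:main}, we force colors along the rays leading to a selected end of
a forest. So does the example in \cite{Pelayo}, which is the closest earlier work, and our
final parity argument is a variant of the one there. That example transmits colors through
ever larger complete bipartite graphs. Expanders can transmit an overwhelming majority
with bounded degree, but an evenly split layer then forces nothing, and the main task is
to rule out such layers. We let each layer drive two others with opposite biases, so that
at least one of the two becomes nearly unanimous. A bias requires a preferred color, which
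the symmetry of the problem does not supply. We therefore store each bit relative to its
own reference color, and translate between references using small circuits.

The category argument shows that no example as in Theorem \ref{intro:main} with
$\alpha \le 1/2$ is close to being acyclic.

\begin{introtheorem} \label{intro:trees}
  Suppose that $X$ is a Polish space, $T$ is an acyclic Borel graph on $X$ of bounded
  degree, and $G$ is a Borel graph on $X$ whose edges join points at uniformly bounded
  $T$-distance. Then $G$ has a Borel unfriendly coloring on a comeager $G$-invariant Borel
  set.
\end{introtheorem}

This applies, for instance, to free Borel actions of finitely generated free groups, with
any finite generating set. The conclusion was known for acyclic graphs of degree at least
two, by Conley--Marks--Unger \cite[Theorem 1.7]{ConleyMarksUnger}, and for graphs of
maximum degree at most four \cite[Corollary D]{Pelayo}.

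An \emph{algorithm of locality $r$} assigns a random coloring to each graph on
$\{1, \ldots, N\}$, in such a way that the law of its restriction to any set $A$ depends
only on the edges with an endpoint within distance $r$ of $A$. This includes the $r$-round
algorithms of the deterministic, randomized, and quantum LOCAL models of distributed
computing (see \cite{GavoilleKosowskiMarkiewicz}).

\begin{introtheorem} \label{intro:local}
  Suppose that $\alpha > 1/3$. Then there exist $\Delta \in \N$ and $\gamma > 0$ such that
  for all sufficiently large $N$ and every algorithm of locality at most $\gamma \log N$,
  there is a graph on $\{1, \ldots, N\}$ of maximum degree at most $\Delta$ on which the
  output is $\alpha$-unfriendly with probability at most $2^{-N^\gamma}$.
\end{introtheorem}

In that literature, unfriendly colorings are called locally optimal cuts. For bounded
degree, the best randomized lower bound was $\Omega(\log \log N)$ (see \cite{NotSoWeak}
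and \cite[Table 2]{ChangDolatabadi}). Balliu et al.\ \cite{Potential} gave a randomized
algorithm using $O(\log^6 N)$ rounds, asked whether $\log \log N$ is the true complexity,
and noted the lack of any non-trivial quantum lower bound. Together with their algorithm,
Theorem \ref{intro:local} shows that both complexities are $\log^{\Theta(1)} N$ for every
sufficiently large degree bound.

The combinatorial construction occupies \S\ref{forced}. A sufficient condition for Borel
unfriendly colorings, needed only for Theorem \ref{intro:trees}, is given in
\S\ref{Borel}. Theorems \ref{intro:main}--\ref{intro:trees} are proved in
\S\ref{measurable}, and Theorem \ref{intro:local} in \S\ref{distributed}.

\section{Forced colorings} \label{forced}

Definability plays no role in this section. Theorems \ref{intro:main} and
\ref{intro:local} only become weaker as $\alpha$ grows, so fix $1/3 < \alpha \le 1/2$.
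Every color below is determined by the following observation:
\begin{quote}
  If $c$ is $\alpha$-unfriendly at $x$ and more than $(1 - \alpha) \deg(x)$ neighbors of
  $x$ have color $a$, then $c(x) = -a$.
\end{quote}
As $1 - \alpha < 2/3$, two thirds of the neighbors always suffice. For the same reason, we
can fix a positive integer $M$ and $0 < \eta < 1/2$ with
\begin{equation} \label{constants}
  2M > (1 - \alpha)(3M + 1) \quad \text{and} \quad
  1 - 2\eta > (1 - \alpha)(3/2 + 2\eta).
\end{equation}
Fix also an even integer $j \ge \eta^{-3}$.

A \emph{circuit} is a finite graph whose vertices are divided into an independent set $U$
of \emph{terminals} and a set of \emph{gates}, one of which is the \emph{output}. It sits
in a larger graph \emph{with load $m$} if its gates acquire no new neighbors, except for
at most $m$ new neighbors of the output. There is no restriction on the terminals. The
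circuit \emph{computes} a partial function $\phi$ from $\signs^U$ to $\signs$ \emph{with
load $m$} if, whenever it sits in a graph with load $m$, every coloring $c$ which is
$\alpha$-unfriendly at the gates and satisfies $c \res U \in \dom(\phi)$ gives the output
the color $\phi(c \res U)$. We say that $\phi$ is \emph{realizable} if some circuit
computes it with load one. Copies of circuits will always have disjoint sets of gates,
although they may share terminals.

The simulation of Boolean circuits by locally optimal cuts goes back at least to
Sch\"affer--Yannakakis \cite{SchafferYannakakis}. We need only a simple form of it.
Operations on partial functions are defined on the intersection of their domains.

\begin{proposition} \label{forced:closure}
  Suppose that $\phi$, $\psi$, and $\chi$ are realizable and $m \ge 1$. Then each of $\phi$
  and $-\phi$ is computed by a circuit with load $m$, and both $\maj(\phi, \psi, \chi)$ and
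  the product $\phi \psi \chi$ are realizable.
\end{proposition}

\begin{proof}
  A new gate joined to the outputs of $2m$ copies of a circuit for $\phi$ computes $-\phi$
  with load $m$. Applying this to $-\phi$ gives $\phi$. A new gate joined to the outputs
  of $M$ copies of each of the three given circuits has degree at most $3M + 1$ under load
  one, and at least $2M$ of its neighbors have color $\maj(\phi, \psi, \chi)$. By
  \eqref{constants}, it computes $-\maj(\phi, \psi, \chi)$, which we can then negate.
  Finally,
  \begin{equation*}
    \phi \psi \chi =
    \maj \bigl( -\maj(\phi, \psi, \chi), \ \phi, \ \maj(-\phi, \psi, \chi) \bigr),
  \end{equation*}
  since both sides are $\phi$ when $\psi = \chi$, and $-\phi$ when $\psi = -\chi$.
\end{proof}

A \emph{cell} $u$ consists of a \emph{register} $S_u$ of $2M$ vertices and a disjoint
\emph{reference} $R_u$ of three vertices. If a coloring $c$ is constant on $R_u$, then we
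write $r_u$ for its value there, and define the \emph{state} of $u$ by
\begin{equation*}
  t_u = \frac{r_u}{2M} \sum_{x \in S_u} c(x) \in [-1, 1].
\end{equation*}
For $\beta \in \signs$, define a partial function $\theta_\beta$ on $[-1, 1]$ by
\begin{equation*}
  \theta_\beta(t) =
  \begin{cases}
    \beta & \text{if } \beta t \ge 0, \\
    -\beta & \text{if } t = -\beta.
  \end{cases}
\end{equation*}
Thus $\theta_\beta$ reads the states $\pm 1$ correctly and resolves a tie in favor of
$\beta$.

\begin{proposition} \label{forced:links}
  Suppose that $u$ and $v$ are disjoint cells and $\beta, \sigma \in \signs$. Then:
  \begin{enumerate}
    \item Some circuit with terminals $S_u \cup R_u \cup R_v$ computes
      $-\sigma \theta_\beta(t_u) r_v$ with load $2M$.
    \item Some circuit with terminals $R_v$ computes $-\sigma \beta r_v$ with load $2M$.
  \end{enumerate}
\end{proposition}

\begin{proof}
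  A single gate joined to $R_v$ computes $-r_v$ with load one, and similarly for $u$. So
  (2) follows from Proposition \ref{forced:closure}.

  Now join a new gate to $S_u$ and to the outputs of $M$ copies of a circuit for
  $\beta r_u$. Under load one, its degree is at most $3M + 1$. If $\beta t_u \ge 0$, then at
  least $M$ vertices of $S_u$ have color $\beta r_u$, so at least $2M$ neighbors of the
  gate do. If $t_u = -\beta$, then all $2M$ vertices of $S_u$ have color $-\beta r_u$. By
  \eqref{constants}, the gate computes $-\theta_\beta(t_u) r_u$. As
  $\theta_\beta(t_u) r_v$ is the product of $\theta_\beta(t_u) r_u$, $r_u$, and $r_v$,
  Proposition \ref{forced:closure} yields (1).
\end{proof}

For each pair $(\beta, \sigma)$, fix circuits as in (1) and (2), and call them the
\emph{link} and the \emph{bias} of \emph{type} $(\beta, \sigma)$. After adding isolated
gates, we can assume that all eight circuits have the same number $C$ of gates. Set
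\begin{equation*}
  \lambda = \lceil C / \eta \rceil \quad \text{and} \quad k = j \lambda,
\end{equation*}
so that $k$ is even and $2jC \le 2 \eta k$.

The links will be arranged along expanders. Restoring a nearly unanimous bundle of wires
by majority votes is an idea of von Neumann \cite{vonNeumann}, which Pippenger
\cite{Pippenger} implemented using expanders. The following source of them is convenient.

\begin{theorem}[Marcus--Spielman--Srivastava] \label{forced:Ramanujan}
  Suppose that $d \ge 3$ and $m \ge 1$. Then there is an $m \times m$ matrix $A$ of natural
  numbers, whose rows and columns all sum to $d$, such that
  $\|Ag\|_2 \le 2 \sqrt{d - 1} \, \|g\|_2$ for every vector $g$ whose entries sum to zero.
\end{theorem}

\begin{proof}
  Take the biadjacency matrix of a $d$-regular bipartite Ramanujan multigraph on $2m$
  vertices, as provided by \cite{MarcusSpielmanSrivastava}.
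\end{proof}

\begin{proposition} \label{forced:sampler}
  Suppose that $I$ and $J$ are non-empty finite sets with $|J| = \lambda |I|$. Then there
  is a bipartite multigraph between them, in which the points of $I$ have degree $k$ and
  the points of $J$ have degree $j$, such that for every $P \subseteq J$, at least
  $(1 - \eta) |I|$ points of $I$ send at least $(|P| / |J| - \eta) k$ edges to $P$.
\end{proposition}

\begin{proof}
  Identify $J$ with $I \times \{1, \ldots, \lambda\}$, take $A$ as in Theorem
  \ref{forced:Ramanujan} for $d = j$ and $m = |I|$, and place $A(i, i')$ edges between $i$
  and each $(i', l)$. The degrees are as required. Set $p = |P| / |J|$, and let $g(i')$ be
  the proportion of $l$ for which $(i', l) \in P$. Then $q = Ag / j$ gives the proportion
  of the edges at each point of $I$ which lead to $P$. As $g$ has mean $p$ and values in
  $[0, 1]$, its variance is at most $1/4$. So the mean of $(q - p)^2$ is at most
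  $(j - 1) / j^2 \le \eta^3$. It follows that $q(i) < p - \eta$ for at most $\eta |I|$
  points $i$.
\end{proof}

It is essential that $j$ does not depend on $\lambda$. This is what allows the links
entering a register to outweigh those leaving it. For each $n \in \N$, fix such a
multigraph $H_n$ between $\{1, \ldots, \lambda^n\}$ and $\{1, \ldots, \lambda^{n+1}\}$.

A \emph{labeled forest} is a set $Y$ equipped with a \emph{level} function $Y \to \N$, an
at most two-to-one partial function $f$ from $Y$ to $Y$ which raises levels by one, and a
type $(\beta_y, \sigma_y)$ for each $y \in \dom(f)$. We call $y$ a \emph{child} of $f(y)$.
The graph $G_Y$ is built as follows.
\begin{enumerate}
  \item[(a)] Each $y \in Y$ of level $n$ has its own cells, indexed by
    $\{1, \ldots, \lambda^n\}$. Each cell $v$ has $(3k + 4j) C$ further vertices, its
    \emph{anchors}, whose neighborhood is $R_v$.
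  \item[(b)] If $y \in \dom(f)$ has level $n$, then for each edge of $H_n$, viewed as
    joining a cell $v$ of $y$ to a cell $u$ of $f(y)$, there is a copy of the link of type
    $(\beta_y, \sigma_y)$ with terminals $S_u \cup R_u \cup R_v$. Its output is joined to
    every vertex of $S_v$. We say that it \emph{leaves} $u$ and \emph{enters} $v$.
  \item[(c)] If $y \in \dom(f)$, then for each cell $v$ of $y$ there are $k/2$ copies of the
    bias of type $(\beta_y, \sigma_y)$ with terminals $R_v$. Their outputs are joined to
    every vertex of $S_v$. We say that they too \emph{enter} $v$.
\end{enumerate}
There are no other vertices or edges. The vertices \emph{belonging to $y$} are those of its
cells, their anchors, and the gates of the circuits entering them. At most $3k/2$ circuits
enter a cell and at most $2j$ leave it, so the degree of $G_Y$ is bounded independently of
$Y$.

\begin{proposition} \label{forced:reference}
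  Suppose that $Y$ is a labeled forest, $y \in Y$, and $c$ is a coloring of $G_Y$ which is
  $\alpha$-unfriendly at the vertices belonging to $y$. Then $c$ is constant on the
  reference of each cell of $y$.
\end{proposition}

\begin{proof}
  Let $a$ be the majority color of such a reference $R_v$. Every anchor of $v$ has color
  $-a$. A vertex of $R_v$ is adjacent to at most $(3k/2 + 2j) C$ gates, so at least two
  thirds of its neighbors are anchors. It therefore has color $a$.
\end{proof}

In this situation all cells of $y$ have states. We say that $y$ is \emph{decided}, with
\emph{value} $a \in \signs$, if the proportion of its cells with state $a$ is at least
$1 - \eta$. The next proposition is the purpose of the construction.

\begin{proposition} \label{forced:main}
  Suppose that $Y$ is a labeled forest, $y \in \dom(f)$ has type $(\beta, \sigma)$, and $c$
  is a coloring of $G_Y$ which is $\alpha$-unfriendly at the vertices belonging to $y$ or
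  $f(y)$. Then:
  \begin{enumerate}
    \item If $\beta t_u \ge 0$ for at least half of the cells $u$ of $f(y)$, then $y$ is
      decided with value $\sigma \beta$.
    \item If $f(y)$ is decided with value $a$, then $y$ is decided with value $\sigma a$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Let $v$ be a cell of $y$. Each vertex of $S_v$ has degree at most
  $3k/2 + 2jC \le (3/2 + 2\eta) k$. By \eqref{constants}, the following holds for each
  $e \in \signs$:
  \begin{enumerate}
    \item[$(*)$] If the outputs of at least $(1 - 2\eta) k$ circuits entering $v$ have color
      $-e r_v$, then $t_v = e$.
  \end{enumerate}

  For (1), apply Proposition \ref{forced:sampler} to the set $P$ of cells $u$ of $f(y)$
  with $\beta t_u \ge 0$. For a proportion at least $1 - \eta$ of the cells $v$ of $y$, at
  least $(1/2 - \eta) k$ of the links entering $v$ leave cells in $P$. Their outputs have
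  color $-\sigma \beta r_v$, as do those of the $k/2$ biases. So $(*)$ gives
  $t_v = \sigma \beta$.

  The case $a = \beta$ of (2) follows from (1). If $a = -\beta$, then apply Proposition
  \ref{forced:sampler} to the set $P$ of cells of $f(y)$ with state $a$. For a proportion
  at least $1 - \eta$ of the cells $v$ of $y$, at least $(1 - 2\eta) k$ of the links
  entering $v$ leave cells in $P$. Their outputs have color $-\sigma a r_v$, so $(*)$ gives
  $t_v = \sigma a$.
\end{proof}

\begin{corollary} \label{forced:children}
  Suppose that $Y$ is a labeled forest, $y \in Y$ has children $y_0$ and $y_1$ with
  $\beta_{y_0} \neq \beta_{y_1}$, and $c$ is a coloring of $G_Y$ which is
  $\alpha$-unfriendly at the vertices belonging to these three points. Then $y_0$ or $y_1$
  is decided.
\end{corollary}

\begin{proof}
  Either $t_u \ge 0$ for at least half of the cells $u$ of $y$, or $t_u \le 0$ for at least
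  half of them. So Proposition \ref{forced:main}(1) applies to one of the children.
\end{proof}

\section{Borel colorings} \label{Borel}

Two standard facts are used in this section and the next. By the Lusin--Novikov theorem, a
Borel set with countable vertical sections has a Borel projection and is a countable union
of graphs of Borel partial functions \cite[Theorem 18.10]{Kechris}. And the vertex set of a
locally finite Borel graph is a countable union of independent Borel sets
\cite[Proposition 4.5]{KechrisSoleckiTodorcevic}. A Borel equivalence relation with
countable classes is \emph{smooth} if some Borel set meets each class exactly once.

The following criterion ensures that every cascade of forced changes is finite. Its proof
runs the flip sequence of \cite{ConleyTamuz} from a well-chosen initial coloring. The use
of optimality under finite changes to stop cascades also appears in \cite{Potential}.

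\begin{proposition} \label{Borel:repair}
  Suppose that $X$ is a standard Borel space, $G$ is a locally finite Borel graph on $X$,
  $E$ is a smooth Borel equivalence relation on $X$ with countable classes, and
  $K \in \N$. Suppose also that every finite $G$-connected set $S$ is incident with at most
  $K + |S| / 2$ edges whose endpoints are $E$-inequivalent. Then $G$ has a Borel unfriendly
  coloring.
\end{proposition}

\begin{proof}
  Let $H$ consist of the edges of $G$ with $E$-equivalent endpoints. Call a coloring
  \emph{optimal} if no modification on a finite set $S$ decreases the number of
  monochromatic $H$-edges incident with $S$. On a single $E$-class, this is a conjunction of
  countably many clopen conditions, which is satisfied by any limit of maximum cuts along an
  exhaustion by finite sets. As $E$ is smooth, we can enumerate each class in a Borel
  fashion. Let $c_0$ be the lexicographically least optimal coloring on each class. By
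  compactness, a finite partial coloring extends to an optimal one exactly when it is
  consistent with each finite set of the conditions, so $c_0$ is Borel.

  Call a finite sequence of flips of single vertices, starting from $c_0$, \emph{legal} if
  each flip occurs at a vertex where the current coloring is not unfriendly.

  \begin{lemma} \label{Borel:legal}
    A legal sequence flips each vertex at most $2K$ times.
  \end{lemma}

  \begin{proof}
    Let $S$ be a $G$-connected component of the set of flipped vertices, and let
    $m \ge |S|$ be the number of flips in $S$. Each of these decreases the number of
    monochromatic $G$-edges incident with $S$, and the other flips do not affect these
    edges. By optimality, there is no net decrease among the $H$-edges. So
    $m \le K + |S| / 2 \le K + m / 2$.
  \end{proof}

  Fix independent Borel sets $I_n$ such that each point is in infinitely many of them.
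  Obtain $c_{n+1}$ from $c_n$ by flipping the points of $I_n$ at which $c_n$ is not
  unfriendly. For every $n$ and finite set $A$, some legal sequence flips each point of $A$
  exactly as often as the first $n$ rounds do. Indeed, to pass from $n$ to $n + 1$, take
  such a sequence for $A$ together with its neighbors, and append the flips made in $A$
  during the next round. By Lemma \ref{Borel:legal}, the colorings $c_n$ converge pointwise
  to a Borel coloring $c$. If $c$ were not unfriendly at $x$, then $x$ would be flipped
  again after it and its neighbors had stabilized.
\end{proof}

\section{Measurable colorings} \label{measurable}

We first apply the construction of \S\ref{forced} to a forest over Cantor space.

\begin{theorem} \label{measurable:main}
  Suppose that $1/3 < \alpha \le 1/2$. Then there are a Polish space $X$, a hyperfinite
  Borel graph $G$ on $X$ of bounded degree, and a $G$-quasi-invariant Borel probability
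  measure $\mu$ on $X$ such that no Baire measurable coloring is $\alpha$-unfriendly at
  comeagerly many points, and no $\mu$-measurable coloring is $\alpha$-unfriendly at
  $\mu$-almost every point.
\end{theorem}

\begin{proof}
  We write concatenation as juxtaposition, and equip $2^\N$ with the fair coin measure. Make
  $Y = \N \times 2^\N$ into a labeled forest by declaring, for $i < 2$ and $z \in 2^\N$,
  that $(n, iz)$ has level $n$ and type $((-1)^i, (-1)^i)$, and that
  \begin{equation*}
    f(n, iz) = (n + 1, z).
  \end{equation*}
  Set $G = G_Y$. The vertices belonging to $(n, x)$ are indexed by a finite set $W_n$ which
  does not depend on $x$. So the vertex set of $G$ is
  \begin{equation*}
    X = \{ (n, x, w) \mid n \in \N, \ x \in 2^\N, \ w \in W_n \},
  \end{equation*}
  which we topologize as a disjoint union of countably many copies of $2^\N$. Let $\mu$ be
  a convex combination, with positive coefficients, of the coin measures on these copies.

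  Every edge joins some $(n, iz, w)$ to a vertex $(n, iz, w')$ or $(n + 1, z, w')$, and its
  presence does not depend on $z$. So $G$ is Borel and $\mu$ is $G$-quasi-invariant. Let
  $F_m$ relate two vertices if they are equal, or if they belong to points of $Y$ whose
  forward $f$-orbits contain the same point of level $m$. These are increasing Borel
  equivalence relations with finite classes, and their union contains $G$. Their
  intersections with the connectedness relation show that $G$ is hyperfinite.

  Suppose that $c$ is a coloring of one of the two excluded kinds. Below, \emph{almost
  every} refers to category or to measure, as appropriate. Let $b(x)$ be the state of the
  unique cell of $(0, x)$, or zero if that state is undefined. Then $b$ takes finitely many
  values, and is measurable in the same sense as $c$.

  \begin{lemma} \label{measurable:four}
    Suppose that $n \in \N$ and $s \in 2^n$. Then for almost every $z \in 2^\N$, the four
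    numbers $b(shiz)$, for $h, i < 2$, are not all equal.
  \end{lemma}

  \begin{proof}
    The vertices belonging to $(n + 2, z)$ or its iterated $f$-preimages are those of the
    form $(m, s'z, w)$, where $m \le n + 2$, $s' \in 2^{n + 2 - m}$, and $w \in W_m$. For
    almost every $z$, the coloring $c$ is $\alpha$-unfriendly at all of them. For such $z$,
    Corollary \ref{forced:children} gives $i < 2$ for which $(n + 1, iz)$ is decided, say
    with value $a$. Applying Proposition \ref{forced:main}(2) $n + 1$ times, we see that for
    each $h < 2$, the point $(0, shiz)$ is decided with value
    \begin{equation*}
      (-1)^{s(0) + \cdots + s(n-1) + h} a.
    \end{equation*}
    As this point has only one cell, its value is $b(shiz)$. Hence
    $b(s0iz) \neq b(s1iz)$.
  \end{proof}

  In the case of category, some level set of $b$ is non-meager. So there is a finite binary
  sequence $s$ for which $z \mapsto b(sz)$ is constant on a comeager set. The four numbers
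  in Lemma \ref{measurable:four} then agree for comeagerly many $z$, a contradiction.

  In the case of measure, the Lebesgue density theorem yields $s$ and $a$ for which
  $\{ z \mid b(sz) \neq a \}$ has measure less than $1/4$. The measures of the four sets
  $\{ z \mid b(shiz) \neq a \}$ then sum to less than one. So the four numbers agree on a
  set of positive measure, which is again a contradiction.
\end{proof}

\begin{remark}
  Our degree bound is very large. When $\alpha = 1/2$, no example for category has maximum
  degree below five \cite[Corollary D]{Pelayo}, and the measure cannot be invariant
  \cite[Theorem 1]{ConleyTamuz}. We do not settle whether three-regular Borel graphs have
  Borel unfriendly colorings (see \cite{Pikhurko}), nor whether the constant $1/3$ can be
  lowered.
\end{remark}

The next two propositions give Theorem \ref{intro:variants}.

\begin{proposition} \label{measurable:regular}
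  Suppose that $\alpha = 1/2$ and $d$ is a sufficiently large odd number. Then the graph in
  Theorem \ref{measurable:main} can be taken to be $d$-regular.
\end{proposition}

\begin{proof}
  Consider a complete bipartite graph with sides $A$ and $B$ of size $d \ge 3$. To attach a
  \emph{pad} to a vertex $x$, delete one edge $\{a, b\}$ with $a \in A$ and $b \in B$, and
  join both $a$ and $b$ to $x$. Suppose that a coloring is unfriendly on $A \cup B$, and let
  $e$ be the majority color of $A$. Then all of $B \setminus \{b\}$ has color $-e$, so all
  of $A$ has color $e$, so $b$ has color $-e$. The pad therefore gives $x$ one neighbor of
  each color.

  Let $G$, $X$, and $\mu$ be as constructed above, and let $d$ exceed the maximum degree of
  $G$. Attach a leaf to each vertex of even degree. All degrees are now odd, so we can attach
  pads to the old vertices and the leaves until we have a $d$-regular graph $G'$. If a
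  coloring of $G'$ is unfriendly at $x \in X$ and on its pads, then its restriction to $G$
  is unfriendly at $x$. Indeed, the pads cancel, and if $\deg_G(x) = 2m$, then at least
  $m + 1$ of the $2m + 1$ remaining neighbors disagree with $x$, of which at least $m$ are
  in $X$.

  As $\deg_G$ is continuous, we can view the vertex set of $G'$ as a clopen subset of
  $X \times \N$, whose fiber over $x$ consists of $x$ and the finitely many vertices added
  there. Lift $\mu$ using the uniform measure on each fiber. Hyperfiniteness and
  quasi-invariance are preserved. A comeager or conull set contains the whole fiber over
  almost every $x$, so a coloring of $G'$ of either excluded kind would restrict to one
  of $G$.
\end{proof}

\begin{proposition} \label{measurable:growth}
  Suppose that $\alpha = 1/2$ and $\epsilon > 0$. Then the graph and measure in Theorem
  \ref{measurable:main} can be taken to satisfy condition (2) of Theorem
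  \ref{intro:variants}.
\end{proposition}

\begin{proof}
  We lengthen the links, using layers of slowly growing size as in the lower bound of
  \cite{Potential}. Fix an even number $\ell \ge 2$. Given a circuit computing $\phi$ with
  load one, form its \emph{delay} as follows. Take sets of new gates $V_1, \ldots, V_\ell$
  with $|V_i| = i$, join each completely to the next, and join each vertex of $V_\ell$ to the
  outputs of $\ell + 1$ copies of the circuit, used for that vertex alone. The output is the
  element of $V_1$. Under load one, a strict majority forces $V_\ell$ to have color $-\phi$,
  then $V_{\ell - 1}$ to have color $\phi$, and so on. Thus the delay computes $\phi$. Its
  output has distance at least $\ell$ from the terminals, and the number of gates has grown
  by a factor $O(\ell^2)$.

  In the proof of Proposition \ref{forced:links}(1), use the delay of the circuit for $r_v$
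  when forming the product. Then delay the product, before adjusting its sign and load. In
  the resulting links, every path from $S_u \cup R_u$ to $R_v$ or to the output has length
  at least $\ell$. Moreover, $C = O(\ell^4)$. As $j$ and $\eta$ do not depend on $\ell$,
  also $k = O(\ell^4)$. So we can choose $\ell$ such that
  $\kappa = (k + 2j + 1)^{1 / \ell}$ is less than $1 + \epsilon$.

  Construct $G$ and $\mu$ using these links, and count anchors as parts of their cells. A
  path can move from one cell to another only by crossing a link, which takes at least
  $\ell$ steps, and at most $k + 2j$ links enter or leave each cell. So a ball of radius $r$
  meets at most $2 \kappa^r$ cells. Each of its points lies in one of these cells, in a
  circuit entering or leaving one of them, or in the circuit containing the center. Hence
  it has $O(\kappa^r)$ points, uniformly in the center.

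  It follows that
  \begin{equation*}
    \nu(A) = \int \sum_{y \in A} (1 + \epsilon)^{-d_G(x, y)} \, d\mu(x)
  \end{equation*}
  defines a finite Borel measure, where points outside the component of $x$ contribute zero.
  If $\phi \colon A \to X$ is a Borel injection sending each point to a neighbor, then
  comparing terms gives $\nu(\phi(A)) \le (1 + \epsilon) \nu(A)$. In particular, $\nu$ is
  $G$-quasi-invariant. As $\mu \le \nu$, every $\nu$-measurable set is $\mu$-measurable and
  every $\nu$-null set is $\mu$-null. So the normalization of $\nu$ is as desired.
\end{proof}

For Theorem \ref{intro:trees}, we cut an acyclic graph sparsely into smooth pieces. As in
\cite{ConleyMiller}, the proof combines the Kuratowski--Ulam theorem with a finite closure
lemma. The choice of sparse sets is that of Marks--Unger \cite{MarksUnger}, and the result
is related to the path decompositions of \cite{ConleyMarksUnger}.

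Note that if $\rho \ge 1$ is an integer, $S$ is a finite connected set in some graph, and
distinct points of $A$ have distance greater than $2\rho$, then
\begin{equation} \label{packing}
  |S \cap A| \le 1 + |S| / \rho.
\end{equation}
For if $|S \cap A| \ge 2$, then the balls of radius $\rho$ about the points of $S \cap A$
are disjoint, and each contains at least $\rho$ points of $S$.

\begin{proposition} \label{measurable:cuts}
  Suppose that $X$ is a Polish space, $T$ is an acyclic locally finite Borel graph on $X$,
  and $R$ is a positive integer. Then there are a comeager $T$-invariant Borel set $Z$ and a
  Borel set $D \subseteq Z$, whose points have pairwise $T$-distance at least $R$, such that
  the connectedness relation of $T \res (Z \setminus D)$ is smooth.
\end{proposition}

\begin{proof}
  Distances, paths, and components refer to $T$, and paths are injective. Set
  $\rho_n = 3R \cdot 2^{n+2}$. For each $n$, cover $X$ by Borel sets $A_{n,i}$, for
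  $i \in \N$, within each of which distinct points have distance greater than $2\rho_n$. For
  every $x$, the set of $p \in \N^\N$ with $x \in \bigcup_n A_{n, p(n)}$ is dense and open.
  As components are countable, the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Kechris}
  yields $p$ for which the union $Z$ of the components contained in
  $\bigcup_n A_{n, p(n)}$ is comeager. Set $A_n = A_{n, p(n)} \cap Z$.

  Let $B_n$ be the smallest superset of $A_0 \cup \cdots \cup A_n$ containing every path of
  length at most $3R$ between two of its points. These sets are Borel and increase to $Z$,
  and distinct components of $B_n$ have distance greater than $3R$.

  \begin{lemma} \label{measurable:closure}
    Every component of $B_n$ has at most $6R(n + 1)$ points.
  \end{lemma}

  \begin{proof}
    Each finite connected subset of $B_n$ lies in a component $S$ of a set obtained from
    finitely many points of $A_0 \cup \cdots \cup A_n$ by successively adding finitely many
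    such paths. By acyclicity, a step that adds anything merges at least two components, and
    it adds fewer than $3R$ points. By induction, a component containing $q$ of the initial
    points therefore has at most $3R(q - 1) + 1$ points. Now \eqref{packing} gives
    \begin{equation*}
      |S| \le 3R \sum_{i \le n} (1 + |S| / \rho_i) \le 3R(n + 1) + |S| / 2. \qedhere
    \end{equation*}
  \end{proof}

  Fix a Borel linear order of $X$. For each component $P$ of $B_n$, let $o$ be the least
  point of the component of $B_{n+1}$ containing $P$. If $o$ has distance greater than $R$
  from $P$, then \emph{mark} the point at distance $R$ from $P$ on the shortest path from $P$
  to $o$. Let $D_n$ be the set of these marks, and set $D = \bigcup_n D_n$. The points of
  $D_n$ lie in $B_{n+1}$, have distance $R$ from $B_n$, and have distance greater than $R$
  from one another. So distinct points of $D$ have distance at least $R$.

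  Suppose that $P$ and $P'$ are distinct components of $B_n$ within a component of $B_{n+1}$
  with least point $o$. Let $z$ be the point nearest to $o$ on the shortest path between $P$
  and $P'$. One end of this path, say $x \in P$, has distance greater than $R$ from $z$. The
  path from $x$ to $o$ passes through $z$ and leaves $P$ at its first step, so it is the
  shortest path from $P$ to $o$. Hence the mark of $P$ lies between $x$ and $z$, and every
  path from $P$ to $P'$ meets $D$.

  It follows that a path in $B_{n+1} \setminus D$ with endpoints in $B_n$ lies in $B_n$. By
  downward induction, the same is true of any path in $Z \setminus D$ with endpoints in
  $B_n$. By Lemma \ref{measurable:closure}, each component of $Z \setminus D$ therefore has
  finite intersection with each $B_n$. The least points of the first non-empty such
  intersections form a Borel set meeting each component exactly once.
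\end{proof}

\begin{theorem} \label{measurable:trees}
  Suppose that $X$ is a Polish space, $T$ is an acyclic Borel graph on $X$ of bounded degree,
  $L$ is a positive integer, and $G$ is a Borel graph on $X$ whose edges join points at
  $T$-distance at most $L$. Then $G$ has a Borel unfriendly coloring on a comeager
  $G$-invariant Borel set.
\end{theorem}

\begin{proof}
  Let $K \ge 1$ bound the number of pairs of points in a $T$-ball of radius $L$. Take $Z$ and
  $D$ as in Proposition \ref{measurable:cuts} for $R = (4K + 3) L$. Let $E$ be the smooth
  equivalence relation on $Z$ whose classes are the components of $T \res (Z \setminus D)$
  and the singletons from $D$. If the endpoints of an edge of $G \res Z$ are
  $E$-inequivalent, then the $T$-path between them contains a point of $D$, and both are
  within $T$-distance $L$ of that point.

  Suppose that $S \subseteq Z$ is finite and $G$-connected. For each point of $D$ within
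  $T$-distance $L$ of $S$, choose a point of $S$ witnessing this. The chosen points have
  pairwise $T$-distance at least $(4K + 1) L$, and hence pairwise $G$-distance greater than
  $4K$. By \eqref{packing}, there are at most $1 + |S| / (2K)$ of them. So $S$ is incident
  with at most $K + |S| / 2$ edges whose endpoints are $E$-inequivalent, and Proposition
  \ref{Borel:repair} applies to $G \res Z$.
\end{proof}

\section{Distributed colorings} \label{distributed}

In a finite labeled forest, the colors at the bottom reveal almost all of the signs placed
far above them. This gives the last of our results.

\begin{theorem} \label{distributed:main}
  Suppose that $1/3 < \alpha \le 1/2$. Then there exist $\Delta \in \N$ and $\gamma > 0$ such
  that for all sufficiently large $N$ and every algorithm of locality at most
  $\gamma \log N$, there is a graph on $\{1, \ldots, N\}$ of maximum degree at most $\Delta$
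  on which the output is $\alpha$-unfriendly with probability at most $2^{-N^\gamma}$.
\end{theorem}

\begin{proof}
  Let $\Delta$ bound the degrees of the graphs $G_Y$. For $n \ge 1$, let $Y$ be the complete
  binary tree with leaves at level $0$ and root at level $2n + 1$. Let $Q$ be the set of its
  $p = 2^n$ points of level $n + 1$. Given $\tau \colon Q \to \signs$, label $Y$ as follows.
  Every first child has type $(1, 1)$, the second child of $y \in Q$ has type
  $(-1, \tau(y))$, and every other second child has type $(-1, 1)$. The corresponding graphs
  $G_\tau$ have a common vertex set of size at most $\Lambda^n$, for a constant
  $\Lambda > 1$. Given large $N$, take the greatest $n$ with $\Lambda^n \le N$, and add
  isolated vertices so that this set becomes $\{1, \ldots, N\}$.

  For $y \in Q$, fix a leaf below each of its two children, and let $u(y)$ and $v(y)$ be the
  cells of these leaves. Suppose that $c$ is an $\alpha$-unfriendly coloring of $G_\tau$. By
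  Proposition \ref{forced:main}(2), the children of decided points are decided. By Corollary
  \ref{forced:children}, no point has two undecided children. So each level has at most one
  undecided point. If $y \in Q$ is decided, then Proposition \ref{forced:main}(2) gives
  \begin{equation*}
    t_{u(y)} t_{v(y)} = \tau(y).
  \end{equation*}
  This equation therefore fails for at most one $y \in Q$. Let $A$ be the set of vertices of
  the cells $u(y)$ and $v(y)$, for $y \in Q$. We have shown that each coloring of $A$ extends
  to an $\alpha$-unfriendly coloring of $G_\tau$ for at most $p + 1$ functions $\tau$.

  Assign height $2m$ to the cells and anchors belonging to points of level $m$, and height
  $2m + 1$ to the gates belonging to such points. The heights of adjacent vertices differ by
  at most one, the set $A$ has height zero, and the edges which depend on $\tau$ have both
  endpoints at height at least $2n$. So for an algorithm of locality at most $n$, the law of
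  the coloring of $A$ does not depend on $\tau$. Averaging over $\tau$, we find one for which
  the probability of success on $G_\tau$ is at most $(p + 1) 2^{-p}$. Finally, if $\gamma$ is
  sufficiently small, then $\gamma \log N \le n$ and $(p + 1) 2^{-p} \le 2^{-N^\gamma}$ for
  all sufficiently large $N$.
\end{proof}

\end{document}
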